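\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\RE}{\mathbb{R}}
\newcommand{\HP}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\av}[1]{\left\langle#1\right\rangle}
\newcommand{\hin}{h^{\mathrm{in}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[2]{\medskip\noindent\underline{Step #1:} (#2)\par\smallskip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Multilayer Hydrostatic Euler Equations]{Global Entropy Solutions of the Multilayer Hydrostatic Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{hydrostatic approximation, large data, compensated compactness, conformal mapping}
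\subjclass[2020]{Primary 35L65; Secondary 35Q31, 35B40, 30C20}

\begin{abstract}
A hydrostatic channel flow made of $n+1$ layers of constant, monotonically ordered vorticity obeys a hyperbolic system of $n$ conservation laws. For every $n$ and all measurable initial data, we show that vanishing viscosity produces a global entropy solution. We also show that every periodic entropy solution tends to a shear flow.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Long waves in an ideal fluid filling the channel $\RE\times[0,1]$ are governed by the hydrostatic Euler equations
\begin{equation}\label{e:HE}
u_t+uu_x+vu_y=-p_x,\qquad u_x+v_y=0,\qquad v|_{y=0}=v|_{y=1}=0,
\end{equation}
with $p=p(t,x)$. The flow rate $\int_0^1u\,dy$ depends on $t$ alone, and we make it zero by a change of frame $x\mapsto x-g(t)$, as in \cite[\S3]{Won15}.

The vorticity $u_y$ is transported, so one may look for flows made of layers of constant vorticity. Fix $n\ge1$ and real numbers
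\begin{equation}\label{e:order}
\omega_0<\omega_1<\dots<\omega_n,\qquad \gamma_j:=\omega_j-\omega_{j-1}.
\end{equation}
This ordering is the discrete form of the local Rayleigh condition.\footnote{The opposite ordering is reduced to \eqref{e:order} by $(x,u)\mapsto(-x,-u)$.} The heights of the interfaces form a point of the simplex
\[
\Delta:=\{h\in\RE^n;\ 0\le h_1\le\dots\le h_n\le1\},
\]
and we set $h_0=0$, $h_{n+1}=1$. The continuous velocity profile with mean zero and with slope $\omega_j$ in the $j$-th layer $h_j<y<h_{j+1}$ is
\begin{equation}\label{e:U}
U(h;y):=\omega_0\Big(y-\frac12\Big)+\sum_{j=1}^n\gamma_j\Big((y-h_j)_+-\frac{(1-h_j)^2}{2}\Big).
\end{equation}
Let $h(t,x)$ be smooth with values in the interior $\Delta^\circ$. As we check in section \ref{s:entropy}, $u=U(h;y)$ solves \eqref{e:HE}, with pressure $P(h):=-\int_0^1U^2dy$, if and only if
\begin{equation}\label{e:sys}
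h_t+F(h)_x=0,\qquad F_j(h):=\int_0^{h_j}U(h;y)\,dy\quad(1\le j\le n).
\end{equation}
The flux $F$ is a polynomial on $\Delta$. Its Jacobian $A=DF$ has entries
\begin{equation}\label{e:A}
A_{jk}=U(h;h_j)\,\delta_{jk}+\gamma_k\min(h_j,h_k)\big(1-\max(h_j,h_k)\big),
\end{equation}
so it is self-adjoint for the scalar product $\xi\cdot\zeta:=\sum_j\gamma_j\xi_j\zeta_j$, which we use throughout. Thus \eqref{e:sys} is a hyperbolic system of $n$ conservation laws. The question studied here is whether it can be solved for all time when the data are large.

For smooth convex profiles, local solutions of \eqref{e:HE} were constructed by Y.~Brenier \cite{Bre99}, whose semi-Lagrangian formulation is the continuous analogue of \eqref{e:sys}; see also \cite{MW12}. These solutions can break down in finite time \cite{CA21}. Convex integration yields global weak solutions of the three-dimensional hydrostatic equations \cite{CM17,BMT26}, but gives no control of the vorticity. For layered flows, shocks were introduced in \cite{SP85}, and self-similar solutions of a Riemann problem in a channel were found in \cite{Che06}. The analogous system with a free surface is hyperbolic under \eqref{e:order} and has Riemann invariants \cite{CEGP17}; in plasma physics it is called a multi-water-bag model \cite{BBBB09}. To our knowledge, global existence for \eqref{e:sys} with general data was known only in the scalar case $n=1$.

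The general theory does not supply an answer. It covers strictly hyperbolic systems with data of small total variation \cite{Gli65,BB05}, and the large data problem is a long-standing one; see \cite{Brs23}. Compensated compactness allows large data for scalar laws \cite{Tar79} and for genuinely nonlinear $2\times2$ systems with an invariant region \cite{DiP83}. For more equations it has been applied to special classes: Temple systems and strictly hyperbolic, genuinely nonlinear rich systems \cite{Ser00,JPP95}, systems with two genuinely nonlinear fields and all others of Temple type \cite{BS94}, and systems in which a scalar law decouples \cite{BaS26}. In general \eqref{e:sys} is not genuinely nonlinear, not strictly hyperbolic on $\Delta$, and not of Temple type; see remark \ref{r:structure}.

Our result, theorem \ref{t:main}, gives a global entropy solution of \eqref{e:sys} for every $n$, every choice of vorticities \eqref{e:order}, and every measurable initial datum. The vorticity may change sign and layers may have zero thickness. The theorem also says that the set of all entropy solutions is precompact, and that periodic solutions converge to shear flows at a rate independent of the data.

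The proof starts from the fact that all particles in a vertical line feel the same force $-p_x$. As a result, the inverse $K$ of the Cauchy transform of the velocity distribution satisfies $K_t+KK_x=-p_x$. This generating function of conservation laws is classical for the Benney equations \cite{Ben73,Zak80}, and its relation with slit mappings is due to J.~Gibbons and S.~Tsarev \cite{GT99}. We add two ingredients. The first is that, up to a quadratic correction, a primitive of $K$ has the resolvent $(A-K)^{-1}$ as its Hessian. This produces a large family of \emph{convex} entropies. The second is a proof that the slits cannot oscillate. It begins with entropies of disjoint supports, as in \cite{Ser86,LPT94}, and then uses analytic continuation and the maximum principle in place of genuine nonlinearity. Section \ref{s:main} contains this argument, and the two lemmas on which it rests are proved in sections \ref{s:slit} and \ref{s:entropy}.

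\section{The Main Theorem and Its Proof}\label{s:main}

\begin{defn}
An \emph{entropy pair} is a pair $(\eta,q)$ of real Lipschitz functions on $\Delta$ with $Dq=D\eta\,A$ almost everywhere. It is \emph{convex} if $\eta$ is convex. A measurable map $h:(0,\infty)\times\RE\to\Delta$ is an \emph{entropy solution} of \eqref{e:sys} with datum $\hin:\RE\to\Delta$ if
\begin{equation}\label{e:entropy}
\iint\big(\eta(h)\phi_t+q(h)\phi_x\big)\,dx\,dt+\int\eta(\hin)\,\phi(0,x)\,dx\ge0
\end{equation}
for every convex pair and every nonnegative $\phi\in C_c^\infty([0,\infty)\times\RE)$.
\end{defn}

The pairs $\pm(h_j,F_j)$ show that an entropy solution is a weak solution.

\begin{thm}[Global Existence, Compactness and Decay]\label{t:main}
Let $n\ge1$ and assume \eqref{e:order}.
\begin{itemize}
\item[(i)] Every measurable $\hin:\RE\to\Delta$ is the datum of a global entropy solution. More precisely, let $\hin_\nu\to\hin$ almost everywhere as $\nu\to0^+$, where each $\hin_\nu$ is smooth, has bounded derivatives, and takes values in a compact subset of $\Delta^\circ$. Then the problem
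\begin{equation}\label{e:visc}
h^\nu_t+F(h^\nu)_x=\nu h^\nu_{xx},\qquad h^\nu(0,\cdot)=\hin_\nu,
\end{equation}
has a global smooth solution with values in $\Delta^\circ$. Every sequence $\nu\to0^+$ has a subsequence along which $h^\nu$ converges in $L^1_{\rm loc}$ to an entropy solution with datum $\hin$.
\item[(ii)] The set of all entropy solutions is precompact in $L^1_{\rm loc}([0,\infty)\times\RE)$.
\item[(iii)] There is a function $\kappa$, depending only on $\omega_0,\dots,\omega_n$ and tending to $0$ at infinity, with the following property. If an entropy solution is $L$-periodic in $x$ and its datum has mean $\bar h$, then
\[
\frac1L\int_0^L|h(t,x)-\bar h|^2\,dx\le\kappa(t/L)\quad\text{for almost every }t>0.
\]
\end{itemize}
\end{thm}

\begin{proof}
We will show that every Young measure generated by viscous solutions, or by entropy solutions, is a Dirac mass. All three assertions follow from this.

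\step{1}{Solve the Viscous Problem}

Let $\theta_j=h_{j+1}-h_j$ and $b_j=\frac12\big(U(h;h_j)+U(h;h_{j+1})\big)$ for $0\le j\le n$. These are polynomials on $\Delta$, and $F_{j+1}-F_j=b_j\theta_j$ with $F_0=F_{n+1}=0$. We extend all of them to $\RE^n$ as polynomials. The semilinear system \eqref{e:visc} has a local smooth solution, which can be continued as long as it stays bounded. Since
\[
\partial_t\theta_j+\partial_x(b_j\theta_j)=\nu\,\partial_x^2\theta_j,
\]
the maximum principle keeps every $\theta_j$ positive. Hence $h^\nu$ stays in $\Delta^\circ$ and is global.

Let $(\eta,q)$ be a convex pair, and let $\eta_\epsilon,q_\epsilon$ be its mollifications in the variable $h$. On compact subsets of $\Delta^\circ$ we have $D^2\eta_\epsilon\ge0$ and $Dq_\epsilon-D\eta_\epsilon A=O(\epsilon)$. Applying the chain rule and letting $\epsilon\to0$, we find
\begin{equation}\label{e:viscent}
\partial_t\eta(h^\nu)+\partial_xq(h^\nu)=\nu\,\partial_x^2\eta(h^\nu)-\lambda_\nu,\qquad\lambda_\nu\ge0.
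\end{equation}
The same argument gives \eqref{e:entropy} for $h^\nu$, with the additional term $\nu\iint\eta(h^\nu)\phi_{xx}$. Testing \eqref{e:viscent} shows that the measures $\lambda_\nu$ are locally bounded, uniformly in $\nu\le1$.

Because $A$ is self-adjoint, $E(h):=\frac12|h|^2$ is an entropy, and for it $\lambda_\nu=\nu|h^\nu_x|^2$. So $\sqrt\nu\,h^\nu_x$ is bounded in $L^2_{\rm loc}$, and $\nu\,\partial_x\eta(h^\nu)\to0$ in $L^2_{\rm loc}$ for every Lipschitz $\eta$.

\step{2}{Derive the Commutation Relation}

Let $\cP$ be the vector space of differences of convex pairs. Consider either a sequence $h^\nu$ with $\nu\to0$, or a sequence of entropy solutions. For $(\eta,q)\in\cP$, the distributions $\partial_t\eta+\partial_xq$ are bounded in $W^{-1,\infty}$. By step 1 or by \eqref{e:entropy}, they are the sum of a locally bounded sequence of measures and a sequence tending to $0$ in $H^{-1}_{\rm loc}$. Murat's lemma \cite{Mur81,Tar79} states that such a sequence is precompact in $H^{-1}_{\rm loc}$.

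Pass to a subsequence that generates Young measures $\mu_{t,x}$ on $\Delta$, and apply the div--curl lemma \cite{Tar79} to a countable subset of $\cP$ that is dense in the uniform norm. For almost every $(t,x)$, the average $\av{\cdot}$ with respect to $\mu=\mu_{t,x}$ then satisfies
\begin{equation}\label{e:comm}
\av{\eta_1q_2-\eta_2q_1}=\av{\eta_1}\av{q_2}-\av{\eta_2}\av{q_1}
\end{equation}
for all $(\eta_1,q_1),(\eta_2,q_2)\in\cP$. By dominated convergence, \eqref{e:comm} extends to bounded pointwise limits of such pairs. We fix one such $\mu$ until the end of step 5.

\step{3}{Introduce the Slit Mappings}

For $h\in\Delta$ let $\alpha=\min_yU(h;y)$, and let $R_j(h)$ be the open interval, possibly empty, with endpoints $U(h;h_j)$ and $U(h;h_{j+1})$. We call the numbers $U(h;h_j)$, $0\le j\le n+1$, the \emph{nodes} of $h$. The image of Lebesgue measure on $[0,1]$ under $U(h;\cdot)$ is
\begin{equation}\label{e:law}
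m\,\delta_\alpha+f(s)\,ds,\qquad f(s)=\sum_{j:\ s\in R_j(h)}\frac1{|\omega_j|}.
\end{equation}
Here $m$ is the thickness of the layer of zero vorticity, and $m=0$ if there is none. Write $f=f_-+f_+$ according to the sign of $\omega_j$. Each of these two sums has at most one term. Since $U$ is convex, both $f_-$ and $f_+$ are nonincreasing on $(\alpha,\infty)$ with the nodes removed.

A \emph{type} is a nonempty set $T$ of indices that contains at most one $j$ with $\omega_j<0$, at most one with $\omega_j>0$, and none with $\omega_j=0$. Its \emph{height} is $\pi\sum_{j\in T}1/|\omega_j|$. Let
\[
O_T:=\big\{h\in\Delta;\ \{j;\ s\in R_j(h)\}=T\text{ for some $s$ that is not a node of $h$}\big\}.
\]
This set is relatively open in $\Delta$. If $f$ has the same value at two points of $(\alpha,\infty)$ that are not nodes, then so do $f_-$ and $f_+$, by monotonicity. Hence
\begin{equation}\label{e:disjoint}
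O_T\cap O_{T'}=\emptyset\quad\text{if $T\ne T'$ have the same height.}
\end{equation}

Let $\Lambda$ be the finite set of all heights. Put $\ell_*=\infty$ if some $\omega_j$ vanishes, and $\ell_*=\max\Lambda$ otherwise. A \emph{level} is an element $\ell\in\Lambda$ with $\ell<\ell_*$. A \emph{strip} is a connected component of $\{w\in\mathbb C;\ 0<\im w<\ell_*,\ \im w\notin\Lambda\}$; the top one may be a half-plane. Finally, let $M=\max_{h,y}|U|$ and
\[
\tau(h):=\begin{cases}\infty&\text{if }m>0,\\ \pi f(\alpha+)&\text{if }m=0,\end{cases}
\qquad\quad
W(h;k):=\int_0^1\frac{dy}{U(h;y)-k},
\]
where $k$ lies in the upper half-plane $\HP$. Note that $\tau\in\Lambda\cup\{\infty\}$, that $\tau\le\ell_*$, and that $\tau=\ell_*$ on $\Delta^\circ$.

\begin{lem}[Slit Mappings]\label{l:slit}
For each $h\in\Delta$, the function $W(h;\cdot)$ maps $\HP$ conformally onto a domain of the form
\[
\Omega(h)=\{0<\im w<\tau(h)\}\setminus\bigcup_{\text{levels }\ell<\tau(h)}\{a+i\ell;\ a\le r_\ell(h)\},
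\]
where $r_\ell(h)\in[-\infty,\infty)$. Put $r_\ell(h)=+\infty$ for levels $\ell\ge\tau(h)$. Let $K(h;w)=\sigma+i\rho$ be the inverse of $W(h;\cdot)$ on $\Omega(h)$, and let $K(h;w)=\alpha$ on the strips above $\tau(h)$. Then the following hold.
\begin{itemize}
\item[(a)] For $w$ in a strip, $K$ is continuous in $h\in\Delta$, and $|K|\le M+1/|w|$.
\item[(b)] For fixed $h$, $K$ extends continuously from each strip to its boundary lines of positive height. It is real on $\im w=\ell_*$ if $\ell_*<\infty$. For a level $\ell$, let $K^+_\ell(a)$ and $K^-_\ell(a)$ be its limits at $a+i\ell$ from above and from below. They coincide and lie in $\HP$ if $a>r_\ell$, and they are real if $a\le r_\ell$.
\item[(c)] The gap $G_\ell:=K^-_\ell-K^+_\ell$ is nonnegative, and $G_\ell(a)>0$ exactly when $\ell\le\tau$ and $a<r_\ell$. Moreover, $G_\ell\not\equiv0$ exactly when $h\in O_T$ for some type $T$ of height $\ell$.
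\item[(d)] If $G_\ell\not\equiv0$, then the midpoint $S_\ell:=\frac12\re(K^-_\ell+K^+_\ell)$ is not constant on $(-\infty,r_\ell)$.
\end{itemize}
\end{lem}

\begin{lem}[Entropies]\label{l:entropy}
The following pairs belong to $\cP$:
\begin{itemize}
\item[(a)] the real and imaginary parts of $\big(K,\frac12K^2+P\big)$, for each $w$ in a strip;
\item[(b)] $\one_{O_T}\big(\int\varphi\,G_\ell\,da,\ \int\varphi\,G_\ell S_\ell\,da\big)$, for each level $\ell$, each type $T$ of height $\ell$, and each nonnegative $\varphi\in C_c^\infty(\RE)$.
\end{itemize}
\end{lem}

We postpone the proofs to sections \ref{s:slit} and \ref{s:entropy}. Taking imaginary parts in lemma \ref{l:entropy}(a), and taking the jump of the real parts across a level, we see that \eqref{e:comm} applies to the pairs
\begin{equation}\label{e:pairs}
(\rho,\rho\sigma)(w)\quad(0<\im w<\ell_*)\qquad\text{and}\qquad(G_\ell,G_\ell S_\ell)(a)\quad(a\in\RE).
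\end{equation}
By lemma \ref{l:slit}(b), both $\rho$ and $\rho\sigma$ are continuous in $w$ across the levels.

\step{4}{Show that the Slits Do Not Oscillate}

Fix a level $\ell$. By lemma \ref{l:slit}(b) and (c), there are $a_0,a_1\in[-\infty,\infty]$ with
\[
\av{\rho(a+i\ell)}>0\iff a>a_0,\qquad\av{G_\ell(a)}>0\iff a<a_1.
\]
Here $a_0$ is the essential infimum of $r_\ell$ with respect to $\mu$, and $a_1$ is its essential supremum over $\{\tau\ge\ell\}$. Call $\ell$ \emph{mixed} if $a_0<a_1$. We claim that no level is mixed. Suppose otherwise, and let $\ell$ be the \emph{highest} mixed level.

Let $a_0<b\le a<a_1$. No state satisfies both $r_\ell<b$ and $r_\ell>a$, so $\rho(b+i\ell)\,G_\ell(a)=0$ on $\Delta$. The left side of \eqref{e:comm} therefore vanishes for the corresponding pairs in \eqref{e:pairs}, and
\[
\frac{\av{\rho\sigma}}{\av{\rho}}(b+i\ell)=\frac{\av{G_\ell S_\ell}}{\av{G_\ell}}(a).
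\]
It follows that both quotients equal one real constant $c$ on $(a_0,a_1)$. Define
\[
\Phi(w):=\tfrac12\av{(K(w)-c)^2},\qquad J(w):=\im\Phi(w)=\av{\rho(\sigma-c)}.
\]
The function $\Phi$ is holomorphic in each strip and continuous up to each level from either side. Its jump at $a+i\ell$ is $\av{G_\ell(a)(S_\ell(a)-c)}$. This is zero for $a_0<a<a_1$ by the choice of $c$, and for $a\ge a_1$ because $G_\ell(a)=0$ almost everywhere. By Morera's theorem, $\Phi$ is holomorphic across the half-line $\{a+i\ell;\ a>a_0\}$.

Consequently $a\mapsto J(a+i\ell)$ is real analytic on $(a_0,\infty)$. It vanishes on $(a_0,a_1)$, hence on all of $(a_0,\infty)$. It also vanishes for $a\le a_0$, where $\rho=0$ almost everywhere. Thus
\begin{equation}\label{e:line}
J=0\quad\text{on the whole line }\im w=\ell.
\end{equation}

Now consider $\Pi=\{\ell<\im w<\ell_*\}$. The function $J$ is bounded and continuous on $\overline\Pi$. It vanishes on $\partial\Pi$ by \eqref{e:line} and lemma \ref{l:slit}(b). Suppose that $J(w)\ne0$ at a point $w\in\Pi$ lying on a level $\ell'$. Then $\av\rho>0$ near $w$. Since $\ell'$ is not mixed, $\av{G_{\ell'}}=0$ near $\re w$, so $\Phi$ is holomorphic near $w$. Thus $J$ is harmonic wherever it is nonzero, and $|J|$ is subharmonic in $\Pi$. The maximum principle for bounded subharmonic functions in a strip or a half-plane gives $J\equiv0$ in $\Pi$.

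Let $\Sigma$ be the strip immediately above $\ell$. We have shown that $\av{\rho\sigma}=c\av\rho$ in $\Sigma$, so \eqref{e:comm} yields
\[
\av{\rho(w)\rho(w')\big(\sigma(w')-\sigma(w)\big)}=0\qquad(w,w'\in\Sigma).
\]
Cauchy's estimates allow us to differentiate in $w'$ at $w'=w$, and we get $\av{\rho^2\nabla\sigma}=0$. By the Cauchy--Riemann equations, $\av{\rho^2\nabla\rho}=0$. Taking the divergence, and using that $\rho$ is harmonic, we arrive at
\[
\av{\rho\,|\partial_wK|^2}=0\quad\text{in }\Sigma.
\]
But $a_0<\infty$, so $\{\tau>\ell\}$ has positive measure. For $h$ in this set, $K(h;\cdot)$ is a conformal map of $\Sigma$ into $\HP$, so $\rho\,|\partial_wK|^2>0$. This contradiction proves the claim.

Let $\tau_0$ be the least value that $\tau$ takes on a set of positive measure. For each level $\ell\le\tau_0$, the inequality $a_1\le a_0$ says that $r_\ell$ is almost everywhere constant. If $\tau_0<\ell_*$, this applies to $\ell=\tau_0$. The constant is then $+\infty$, which means that $\tau=\tau_0$ almost everywhere. The latter is also true if $\tau_0=\ell_*$. Hence $\Omega(h)$ is the same domain for $\mu$-almost all $h$.

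If $\Omega(h)=\Omega(h')$, then $K(h';W(h;\cdot))$ is an automorphism of $\HP$. Since $U$ has mean zero, $W=-1/k+O(k^{-3})$ at infinity for both states. The automorphism is therefore $k+O(1/k)$ at infinity, so it is the identity. We conclude that $W$, $K$ and, by Stieltjes inversion, the measure \eqref{e:law} are the same for $\mu$-almost all $h$.

\step{5}{Identify the Layers}

The measure \eqref{e:law} need not determine $h$, because different types can have the same height. Suppose that two types $T\ne T'$ of the same height $\ell$ satisfy $\mu(O_T)\,\mu(O_{T'})>0$. Only one type has height $\max\Lambda$, so $\ell$ is a level. Apply \eqref{e:comm} to the pairs of lemma \ref{l:entropy}(b) for $(T,\varphi)$ and $(T',\tilde\varphi)$. The left side is zero by \eqref{e:disjoint}. By step 4, the functions $G_\ell$ and $S_\ell$ are the same for almost all $h$. Hence
\[
\int\varphi\,G_\ell\,da\int\tilde\varphi\,G_\ell S_\ell\,da=\int\tilde\varphi\,G_\ell\,da\int\varphi\,G_\ell S_\ell\,da
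\]
for all nonnegative $\varphi,\tilde\varphi\in C^\infty_c(\RE)$. So $S_\ell$ is constant on the nonempty set $\{G_\ell>0\}=(-\infty,r_\ell)$, contrary to lemma \ref{l:slit}(d).

Therefore, on each step of $f$, the layers contributing to \eqref{e:law} are the same for almost all $h$. This determines the thickness $|R_j|/|\omega_j|$ of each layer with $\omega_j\ne0$. The remaining layer, if there is one, has thickness $m$. Thus $\mu$ is a Dirac mass.

\step{6}{Conclude}

Since its Young measures are Dirac masses, the subsequence chosen in step 2 converges in $L^1_{\rm loc}$. This proves (ii). Passing to the limit in the entropy inequalities of step 1 proves (i).

For (iii) we rescale so that $L=1$. The mean of $h(t,\cdot)$ is conserved. The function $e(t)=\int_0^1|h-\bar h|^2dx$ is nonincreasing outside a null set, because $|h-\bar h|^2$ is a convex entropy. Hence $e(t)\le\kappa(t)$ for almost every $t$, where
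\[
\kappa(t):=\sup\,\frac1t\int_0^te(s)\,ds
\]
and the supremum is over all $1$-periodic entropy solutions. Let $t_i\to\infty$, and let $h^i$ be such solutions, with means $\bar h^i$. The functions $h^i(t_it,t_ix)$ are entropy solutions of period $1/t_i$. So $h^i(t_it,t_ix)-\bar h^i$ tends to $0$ weakly in $L^2((0,1)^2)$, and by (ii) it does so strongly. Its squared norm is $t_i^{-1}\int_0^{t_i}e^i(s)\,ds+O(1/t_i)$. Hence $\kappa(t)\to0$ as $t\to\infty$.
\end{proof}

\begin{rem}
When $h$ is discontinuous, the product $vu_y$ in \eqref{e:HE} is not defined, and \eqref{e:sys} takes the place of \eqref{e:HE}. Its shocks conserve the area of each layer and the total horizontal momentum. Since $E$ is uniformly convex, an entropy solution coincides with a Lipschitz solution having the same datum for as long as the latter exists \cite[Chapter 5]{Daf16}. We do not prove uniqueness after shocks have formed. Nor do we treat smooth convex profiles: step 4 uses the finiteness of the set of levels.
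\end{rem}

\begin{rem}\label{r:structure}
Genuine nonlinearity fails already for $n=1$ and $\omega_1=-\omega_0=1$, where $F''=3-6h$. All characteristic speeds coincide at $h=0$. Finally, let $n\ge2$. If \eqref{e:sys} were a Temple system on an open set, the level sets of its Riemann invariants would be mutually orthogonal families of hyperplanes. The eigenvectors of $A$ would then be constant, and the polynomial matrices $A(h)$ would all commute. By \eqref{e:A}, this is not the case.
\end{rem}

\section{Basic Properties of the Slit Mappings}\label{s:slit}

This section contains the proof of lemma \ref{l:slit}. We first describe the Schwarz--Christoffel map $W(h;\cdot)$ for a fixed state $h$, and then let $h$ vary.

\begin{proof}[Proof of lemma \ref{l:slit}]
Since $f$ is a nonincreasing step function on $(\alpha,\infty)$, we can write $f=\sum_{i=1}^N\epsilon_i\one_{(\alpha,s_i)}$ almost everywhere, with $\epsilon_i>0$ and $\alpha=s_0<s_1<\dots<s_N$. The case $N=0$, $m=1$ is allowed. Then
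\begin{equation}\label{e:W}
W(k)=\frac m{\alpha-k}+\sum_{i=1}^N\epsilon_i\log\frac{s_i-k}{\alpha-k},
\end{equation}
and
\begin{equation}\label{e:Wprime}
(\alpha-k)W'(k)=\frac m{\alpha-k}+\sum_{i=1}^N\frac{\epsilon_i(s_i-\alpha)}{s_i-k}.
\end{equation}

\emph{Injectivity.} The right side of \eqref{e:Wprime} has positive imaginary part in $\HP$. The variable $\zeta=\log(k-\alpha)$ ranges over the convex set $0<\im\zeta<\pi$, and there $\im(dW/d\zeta)<0$. Integration along segments shows that $W$ is injective.

\emph{The image.} The Poisson representation of $\im W$ gives $0<\im W<\tau$ in $\HP$. We have $W\to\infty$ at each $s_i$, $0\le i\le N$, and $W\to0$ at infinity. Across the rest of $\RE$ the function $W$ extends analytically, with $\im W=\pi f$. It maps $(-\infty,\alpha)$ onto $(0,\infty)$ and $(s_N,\infty)$ onto $(-\infty,0)$. On $(s_{i-1},s_i)$, the right side of \eqref{e:Wprime} increases strictly to $+\infty$. There are two cases.
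\begin{itemize}
\item[(1)] If $i\ge2$ or $m>0$, it starts from $-\infty$. Then $\re W$ increases strictly from $-\infty$ to a maximum, and decreases strictly back to $-\infty$. The value $\ell$ of $\pi f$ on this interval is a level below $\tau$, and we define $r_\ell$ to be that maximum.
\item[(2)] If $i=1$ and $m=0$, it is positive. Then $\re W$ decreases strictly from $+\infty$ to $-\infty$, and $\im W=\tau$.
\end{itemize}
For the levels $\ell<\tau$ that do not occur in case (1), put $r_\ell=-\infty$. Since $W$ is injective, the boundary of $W(\HP)$ consists exactly of the finite boundary values just listed. So $W(\HP)$ is open and closed in the connected set $\Omega(h)$, and equals it.

\emph{Proof of (b) and (c).} By Carath\'eodory's theorem, the inverse map extends continuously to each side of each edge of $\Omega(h)$, tips included. In case (1) and for $a\le r_\ell$, the values $K^\pm_\ell(a)$ are the solutions of $\re W=a$ in $(s_{i-1},s_i)$. The upper side of the slit corresponds to the part of the interval where $\re W$ increases, because $W$ preserves orientation. Thus $K^+_\ell(a)<K^-_\ell(a)$ for $a<r_\ell$, with equality at $a=r_\ell$. In case (2), if $\ell=\tau$ is a level, then $K^+_\ell=\alpha<K^-_\ell$ on $\RE$. If $\ell>\tau$, then $K^\pm_\ell=\alpha$. All other points on a level belong to $\Omega(h)$. In particular, $G_\ell\not\equiv0$ exactly when $\pi f=\ell$ on some interval. This gives (b) and (c).

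\emph{Proof of (d).} In case (2), $K^+_\ell$ is constant and $K^-_\ell$ is not. In case (1), suppose that $S_\ell=c$ on $(-\infty,r_\ell)$. Then $W(c+s)=W(c-s)$ for small $s>0$, so the rational function $W'$ satisfies $W'(2c-k)=-W'(k)$ identically. The reflection $k\mapsto2c-k$ must then exchange the extreme poles $\alpha$ and $s_N$, and the residues of $W'$ at these poles must be equal. By \eqref{e:W} the residues are $-\sum_i\epsilon_i<0$ and $\epsilon_N>0$, a contradiction.

\emph{Proof of (a).} The bound follows from $|W(k)|\le1/(|k|-M)$ for $|k|>M$. For the continuity, let $h^i\to h$, let $w$ lie in a strip, and put $k_i=K(h^i;w)$. The maps $W(h^i;\cdot)$ converge to $W(h;\cdot)$ locally uniformly in $\HP$. If $w\in\Omega(h)$, Hurwitz's theorem gives $k_i\to K(h;w)$.

Otherwise $m=0$ and $\im w>\tau(h)$, and we must show that $k_i\to\alpha$. If $w\notin\Omega(h^i)$, then $k_i=\alpha(h^i)$, and $\alpha(h^i)\to\alpha$. So it is enough to rule out a subsequence with $W(h^i;k_i)=w$ and $k_i\to k\ne\alpha$. The limit $k$ would be real, since $w\notin\Omega(h)$. Choose $s>\alpha$ such that $k\notin[\alpha,s]$ and $(\alpha,s]$ contains no node of $h$. For large $i$ we have $s\in R_j(h^i)$ if and only if $s\in R_j(h)$. By monotonicity, the measure \eqref{e:law} of $h^i$ then has density at most $\tau(h)/\pi$ on $(s,\infty)$. Hence
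\[
\im w=\im W(h^i;k_i)\le\tau(h)+\frac{\im k_i}{\operatorname{dist}\big(k_i,[\alpha(h^i),s]\big)^2}\longrightarrow\tau(h),
\]
which is impossible.
\end{proof}

\begin{rem}
The slits have a simple meaning. Their heights are fixed by the vorticities, and their tips $r_\ell$ are Riemann invariants; compare \cite{GT99,CEGP17}. A wave slides a tip horizontally. The entropy $\rho(a+i\ell)$ detects the states whose tip lies to the left of $a$, and $G_\ell(a)$ detects those whose tip lies to the right. A persistent oscillation would force both to travel with one mean speed $c$, and step 4 shows that no such speed exists.
\end{rem}

\section{Proof of the Entropy Lemma \ref{l:entropy}}\label{s:entropy}

We begin with the link between \eqref{e:HE} and \eqref{e:sys}.

\begin{prop}\label{p:link}
Let $h(t,x)$ be smooth with values in $\Delta^\circ$, and put $u=U(h;y)$ and $v=-\int_0^yu_x\,dy'$. Then \eqref{e:sys} holds at a point $(t,x)$ if and only if, at that point, $u_t+uu_x+vu_y=-P(h)_x$ in every layer. In that case, for $1\le j\le n+1$ and every smooth $\beta:\RE\to\mathbb C$,
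\begin{equation}\label{e:moment}
\partial_t\int_0^{h_j}\beta(u)\,dy+\partial_x\int_0^{h_j}u\beta(u)\,dy=-P_x\int_0^{h_j}\beta'(u)\,dy.
\end{equation}
\end{prop}

\begin{proof}
Let $Z=u_t+uu_x+vu_y$. In the $j$-th layer, $Z_y=\omega_j(u_x+v_y)=0$. The functions $u$ and $v$ are continuous, so by \eqref{e:U} the jump of $Z$ at $y=h_j$ is
\[
-\gamma_j\big(\partial_th_j+u\,\partial_xh_j-v\big)=-\gamma_j\big(\partial_th_j+\partial_xF_j(h)\big).
\]
Thus \eqref{e:sys} holds exactly when $Z$ is independent of $y$. Since $v=0$ at $y=0,1$, we always have $\int_0^1Z\,dy=\partial_x\int_0^1u^2dy=-P_x$. This proves the equivalence. To get \eqref{e:moment}, integrate
\[
\beta(u)_t+(u\beta(u))_x+(v\beta(u))_y=-P_x\,\beta'(u)
\]
over $0<y<h_j$, and use $\partial_th_j+u\,\partial_xh_j=v$ at $y=h_j$.
\end{proof}

Let $w$ lie in a strip. For $h\in\Delta^\circ$ we have $w\in\Omega(h)$, and $K(h;w)$ is smooth by the implicit function theorem. Using the principal logarithm, define
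\[
g_j:=\int_0^{h_j}\frac{dy}{U-K},\qquad\Psi:=w(K+E)+\int_0^1\log(U-K)\,dy.
\]
These functions are smooth in $h\in\Delta^\circ$ and holomorphic in $w$. Since $\im\frac1{U-K}>0$,
\begin{equation}\label{e:gbound}
0\le\im g_j\le\im w.
\end{equation}
In what follows, $D$ is the derivative with respect to $h$, and $g=(g_1,\dots,g_n)$.

\begin{prop}\label{p:resolvent}
For $h\in\Delta^\circ$ and $\xi\in\RE^n$,
\begin{gather}
D\big(\tfrac12K^2+P\big)=DK\,A,\label{e:Kpair}\\
\partial_w\Psi=K+E,\qquad D\Psi\,\xi=g\cdot\xi,\qquad D^2\Psi(\xi,\xi)=\xi\cdot(A-K)^{-1}\xi.\label{e:Psi}
\end{gather}
Moreover, $\im\Psi(\cdot\,;w)$ extends to $\Delta$ as the entropy of a convex pair.
\end{prop}

\begin{proof}
The function $(t,x)\mapsto h+x\xi-tA(h)\xi$ satisfies \eqref{e:sys} at the origin, and we compute at that point. Put $W_j(k)=\int_0^{h_j}dy/(u-k)$. With $\beta(u)=1/(u-k)$, identity \eqref{e:moment} reads
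\begin{equation}\label{e:Wj}
\partial_tW_j+k\,\partial_xW_j+\partial_xh_j=P_x\,\partial_kW_j.
\end{equation}
For $j=n+1$ we have $W_j=W$ and $\partial_xh_j=0$. Differentiating $W(K)=w$ and using $\partial_kW\ne0$, we obtain
\begin{equation}\label{e:Burgers}
K_t+KK_x=-P_x,
\end{equation}
which is \eqref{e:Kpair}. For $j\le n$, equations \eqref{e:Wj} and \eqref{e:Burgers} show that $g_j=W_j(K)$ satisfies
\[
\partial_tg_j+K\,\partial_xg_j=-\partial_xh_j.
\]
In other words, $Dg\,(A-K)\xi=\xi$. As $A$ has real spectrum and $K\in\HP$, this means that $Dg=(A-K)^{-1}$.

The expression defining $\Psi$ is stationary with respect to $K$, because $W(K)=w$. Hence $\partial_w\Psi=K+E$. Using $\partial U/\partial h_j=\gamma_j(1-h_j-\one_{y>h_j})$, we also get
\[
\frac{\partial\Psi}{\partial h_j}=\gamma_j\big(wh_j+(1-h_j)w-(w-g_j)\big)=\gamma_jg_j.
\]
This proves \eqref{e:Psi}.

Since $A$ is self-adjoint and $\im K>0$, the spectral theorem gives $\im D^2\Psi(\xi,\xi)\ge0$. So $\im\Psi$ is convex, and it is Lipschitz by \eqref{e:gbound}. The matrix $(A-K)^{-1}A$ is symmetric for our scalar product, so the one-form $D\Psi\,A$ is closed on the convex set $\Delta^\circ$. Its imaginary part is bounded, and is therefore the differential of a Lipschitz flux. Both functions extend to $\Delta$ by continuity.
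\end{proof}

The remaining entropies will be dominated by $\im\Psi$, through the following estimates.

\begin{prop}\label{p:harnack}
Let $\Theta$ be holomorphic in a strip $\Sigma$, with $\im\Theta\ge0$. Then
\begin{equation}\label{e:H1}
|\Theta'(w)|\le\frac{2\im\Theta(w)}{\operatorname{dist}(w,\partial\Sigma)}.
\end{equation}
Suppose further that the line $\im w=\ell$ bounds $\Sigma$, and let $w_0\in\Sigma$ and $\varphi\in C^\infty_c(\RE)$. There are $C,\delta_0>0$, independent of $\Theta$, such that
\begin{equation}\label{e:H2}
\Big|\int\varphi(a)\,\Theta'(a+i\ell\pm i\delta)\,da\Big|\le C\im\Theta(w_0)\qquad(0<\delta\le\delta_0),
\end{equation}
where the sign is the one that points into $\Sigma$.
\end{prop}

\begin{proof}
Inequality \eqref{e:H1} is the gradient estimate for the nonnegative harmonic function $\im\Theta$. Take $2\delta_0$ smaller than the width of $\Sigma$. For $a\in\operatorname{supp}\varphi$, Harnack's inequality gives
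\[
\im\Theta(a+i\ell\pm i\delta)\le\frac{2\delta_0}\delta\im\Theta(a+i\ell\pm i\delta_0)\le\frac C\delta\im\Theta(w_0).
\]
By \eqref{e:H1}, $|\Theta'|\le C\delta^{-2}\im\Theta(w_0)$ at these points. Let $I(\delta)$ be the integral in \eqref{e:H2}. Since $\partial_\delta=\pm i\partial_a$ on holomorphic functions, derivatives in $\delta$ can be moved onto $\varphi$. Hence $|I^{(j)}(\delta)|\le C\delta^{-2}\im\Theta(w_0)$ for $0\le j\le3$. Taylor's formula at $\delta_0$ now gives
\[
|I(\delta)|\le C\Big(1+\int_\delta^{\delta_0}\frac{(s-\delta)^2}{s^2}\,ds\Big)\im\Theta(w_0)\le C\im\Theta(w_0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of lemma \ref{l:entropy}]
For fixed $h\in\Delta^\circ$ and $\xi\in\RE^n$, proposition \ref{p:harnack} applies to $\Theta=g_j$ and to $\Theta=D^2\Psi(\xi,\xi)$. By \eqref{e:Psi}, their derivatives in $w$ are $\gamma_j^{-1}\partial_{h_j}(K+E)$ and $D^2(K+E)(\xi,\xi)$.

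(a) Let $d$ be the distance from $w$ to the boundary of its strip. By \eqref{e:H1} and \eqref{e:gbound}, $K$ is Lipschitz on $\Delta^\circ$. It is then Lipschitz on $\Delta$ by lemma \ref{l:slit}(a), and \eqref{e:Kpair} shows that the real and imaginary parts of $(K,\frac12K^2+P)$ are entropy pairs. Again by \eqref{e:H1},
\[
|D^2(K+E)(\xi,\xi)|\le\frac2d\,D^2(\im\Psi)(\xi,\xi).
\]
So $\re K$ becomes convex when we add the convex entropy $E+\frac2d\im\Psi$, and $\im K$ becomes convex when we add $\frac2d\im\Psi$. Both pairs therefore belong to $\cP$.

(b) For small $\delta>0$ consider the entropy pair
\[
(\eta^\delta,q^\delta):=\re\int\varphi(a)\Big[\big(K,\tfrac12K^2\big)\Big]^{w=a+i\ell-i\delta}_{w=a+i\ell+i\delta}\,da,
\]
in which $P$ has cancelled. We may replace $K$ by $K+E$ in the first component, since $E$ cancels too. Choose points $w_+$ and $w_-$ in the two strips adjacent to $\ell$. By \eqref{e:H2}, the functions $\eta^\delta$ are Lipschitz uniformly in $\delta$, and $\eta^\delta+\eta_0$ is convex, where
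\[
\eta_0:=C\big(\im\Psi(\cdot\,;w_+)+\im\Psi(\cdot\,;w_-)\big)
\]
does not depend on $\delta$. The $q^\delta$ are uniformly Lipschitz as well, because $Dq^\delta=D\eta^\delta A$. As $\delta\to0$, these pairs converge pointwise on $\Delta$ to
\[
(\eta,q):=\Big(\int\varphi\,G_\ell\,da,\ \int\varphi\,G_\ell S_\ell\,da\Big).
\]
Their gradients converge weakly-$*$, so $(\eta,q)$ is an entropy pair, and $\eta+\eta_0$ is convex. Note that $\eta\ge0$ and $|q|\le C\eta$.

It remains to localize. Let $V=O_T\cap\{\eta>0\}$. By lemma \ref{l:slit}(c) and \eqref{e:disjoint}, the set $\{\eta>0\}$ is covered by the disjoint open sets $O_{T'}$ with $T'$ of height $\ell$. Hence $\eta=q=0$ on the boundary of $V$ relative to $\Delta$. It follows that $\one_{O_T}(\eta,q)=\one_V(\eta,q)$ is Lipschitz, with gradient $\one_V(D\eta,Dq)$ almost everywhere. So it is an entropy pair.

Finally, let $\chi=\one_V\eta+\eta_0$. Near a point of $V$, $\chi$ equals the convex function $\eta+\eta_0$. At any other point, $\chi$ is touched from below by the convex function $\eta_0$. Thus for every $h\in\Delta^\circ$ we have $2\chi(h)\le\chi(h+\xi)+\chi(h-\xi)$ for all small $\xi$. A continuous function with this property is convex. Hence $\one_V\eta=\chi-\eta_0$ is a difference of convex entropies, and the pair belongs to $\cP$.
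\end{proof}

\end{document}
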